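\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
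\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The rational torsion subgroups of Jacobians of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a prime $\ell\geq5$, Yoo gave necessary conditions for the Jacobian of the Shimura curve of discriminant $pq$ to have a rational point of order $\ell$. We determine the $\ell$-primary rational torsion subgroup of the Jacobian of $X_0^D(M)$ for every discriminant $D>1$, every square-free level $M$ and every $\ell\geq5$. The answer is a presentation by Frobenius symbols and Pfaffians. In discriminant $pq$ and level $1$ it is the $\ell$-part of $K_2(\Z[1/pq])/\langle\{p,q\}\rangle$.
\end{abstract}
\maketitle

\section{Introduction}
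Let $D>1$ be a product of an even number of distinct primes, and let $M$ be a square-free integer prime to $D$. Let $X_0^D(M)$ be the Shimura curve over $\Q$ of discriminant $D$ and level $M$, and let $J_0^D(M)$ be its Jacobian. We write $J^D$ when $M=1$.

The rational torsion of the modular Jacobian $J_0(N)$ comes from the cusps. This is due to Mazur \cite{M77} for prime $N$, and to Ohta \cite{Oh14} for square-free $N$ away from $6$; a recent preprint \cite{NNWZZ} treats all $N$. A Shimura curve has no cusps, and we know of no conjecture describing $J_0^D(M)(\Q)_{\mathrm{tors}}$. The best general result known to us is that of Yoo \cite[Theorem 1.2]{Yo16}: if $J^{pq}$ has a rational point of prime order $\ell\geq5$, then either $p\equiv q\equiv1\pmod\ell$, or one of the two primes is $1$ modulo $\ell$ and the other is an $\ell$-th power modulo it. His method is to study kernels of Eisenstein ideals through component groups.\footnote{For the Hecke action on the component groups of modular Jacobians, see Ribet \cite{R90}, Edixhoven \cite{Ed91} and Kim--Yoo \cite{KY}. The last paper, which was motivated by such kernels, was our starting point.} In this article we compute $J_0^D(M)(\Q)_{\mathrm{tors}}$ for all $D$ and $M$, apart from its $2$- and $3$-primary parts, which we do not treat.

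We begin with the case of two primes.

\begin{thm}\label{thm:pq}
After inverting $6$, there are isomorphisms of abelian groups
\[
J^{pq}(\Q)_{\mathrm{tors}}\simeq(\F_p^\times\times\F_q^\times)/\langle(q,p^{-1})\rangle\simeq K_2(\Z[1/pq])/\langle\{p,q\}\rangle .
\]
In particular, Yoo's conditions are also sufficient.
\end{thm}

For example, $3$ has order $8$ modulo $41$, so $J^{123}$ has a rational point of order $5$. On the other hand $J^{33}$ has none, although $11\equiv1\pmod5$.

The general statement requires some notation. Fix a prime $\ell\geq5$, which may divide $DM$, and let $N$ be the prime-to-$\ell$ part of $DM$. For a set $\Omega$ of prime divisors of $DM$, let $J_0^D(M)(\Q)[\ell^\infty]^\Omega$ be the subgroup on which the Atkin--Lehner involution $W_p$ acts by $-1$ for $p\in\Omega$ and by $+1$ for $p\notin\Omega$. The $\ell$-primary torsion is the direct sum of these subgroups. Put
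\[
S:=\{p\mid D:p\notin\Omega\}\cup\{p\mid M:p\in\Omega\},\qquad
\e_p:=\begin{cases}1&\text{if }p\in S,\\-1&\text{otherwise.}\end{cases}
\]
In \S\ref{sec:symbols} we attach $\ell$-adic integers $\lambda_{pq}$, $\gamma_{pr}$ and $\theta_{pqr}$ to these primes. They record the Frobenius element at $p$ in, respectively, the Kummer extension of $q$, an extension of type $\mu_{\ell^n}^{\otimes-1}$ ramified at $r$, and a central extension of the compositum of these. Thus $\lambda_{pq}$ is a power residue symbol and $\theta_{pqr}$ is a triple symbol in the style of R\'edei. No modular forms enter their definition.

Take variables $x_p$ for $p\in S$ and $y_r$ for $r\mid N$, and read all other $x_p$ and $y_r$ as $0$. Let
\[
\cE:=\Z_\ell[x,y]\Big/\Big(x_p^2,\ x_py_p\ \ (p\in S),\quad(1-\e_pp)y_p+x_p\sum_{r\mid N}\gamma_{pr}y_r^2\ \ (p\mid N)\Big).
\]
Let $E\subset\cE$ be spanned by the monomials that have the same degree in $x$ as in $y$, and whose degree in $(x_p,y_p)$ is odd exactly when $p\mid D$. Define an alternating matrix $\mathbf a=(a_{pq})_{p,q\in S}$ by
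\begin{equation}\label{eq:a}
a_{pq}:=\lambda_{pq}y_px_q-\lambda_{qp}x_py_q+x_px_q\sum_{r\neq p,q}\theta_{pqr}y_r^2\qquad(p\neq q).
\end{equation}
Let $\mathbf a^{(p)}$ be obtained by deleting row and column $p$. The Pfaffian of the empty matrix is $1$.

\begin{thm}\label{thm:main}
The Pontryagin dual of $J_0^D(M)(\Q)[\ell^\infty]^\Omega$ is isomorphic to
\begin{enumerate}
\item $E/\langle\Pf(\mathbf a)\rangle$ if $\Omega=\emptyset$;
\item $E/\langle x_py_q\Pf(\mathbf a^{(p)}):p\in S\rangle$ if $\Omega=\{q\}$;
\item $E$ if $\#\Omega\geq2$.
\end{enumerate}
\end{thm}

For $J_0(N)$ with $N$ square-free, these eigenspaces are cyclic \cite{Oh14}. For Shimura curves they can be far from cyclic.

\begin{cor}\label{cor:rank}
If no prime divisor of $DM$ is $\pm1$ modulo $\ell$, then $J_0^D(M)(\Q)[\ell]=0$. If $D$ has $2k$ prime divisors, $t$ of which are $1$ modulo $\ell$, then the subgroup of $J_0^D(M)(\Q)[\ell]$ fixed by all $W_p$ has dimension at least $\binom tk-1$.
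\end{cor}

The main idea is to adjoin square roots of the monodromy operators to a Galois deformation ring. We show that the $\Lambda$-adic Tate modules and supersingular modules of all discriminants $\delta>1$ are graded pieces of the resulting ring (Theorem \ref{thm:structure}). In weight two, the reciprocity law of class field theory imposes a syzygy on the equations of this ring, and the Pfaffians come from that syzygy.

Several ingredients have antecedents. A description of this kind is predicted by the conjectures of Zhu \cite{Zh} and Emerton--Gee--Hellmann \cite{EGH}. At non-Eisenstein primes, Helm \cite{He07} compared Shimura curves through their character groups, following Ribet \cite{R90}, and Manning \cite{Ma21} used self-duality to identify their cohomology. Our local condition refines the ``unramified-or-Steinberg'' condition of Wake and Wang-Erickson \cite{WWE}, and like them we follow Ohta in using $W_p$ instead of $U_p$. The ideals in \S\ref{sec:pf} are of the type studied by Huneke--Ulrich \cite{HU} and Kustin \cite{Ku86}.

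\section{A graded deformation ring}\label{sec:ring}
In this section and the next, $N>1$ is any square-free integer prime to $\ell$, and $\e_p=\pm1$ is any choice of signs for $p\mid N$. We write $\delta$ for a divisor of $N$ and $\nu(\delta)$ for its number of prime factors, and we put $n:=\nu(N)$. Let $\chi$ be the $\ell$-adic cyclotomic character and $\omega$ its reduction.

Let $G$ be the Galois group over $\Q$ of the maximal pro-$\ell$ extension of $\Q(\mu_\ell)$ unramified outside $N\ell$. For $p\mid N\ell$, fix decomposition and inertia groups $G_p\supset I_p$ and an arithmetic Frobenius element $\varphi_p$, with $\chi(\varphi_\ell)=1$. Fix a subgroup $\Delta\subset I_\ell$ of order $\ell-1$ and an element $\gamma\in I_\ell$ with $\chi(\gamma)=1+\ell$. We also fix a generator of $\Z_\ell(1)$. For $p\mid N$ it determines a generator $\sigma_p$ of $I_p$, and $\varphi_p\sigma_p\varphi_p^{-1}=\sigma_p^p$.

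\begin{lem}\label{lem:coh}
Let $i\in\{-1,0,1\}$.
\begin{enumerate}
\item The map $H^2(\Z[1/N\ell],\F_\ell(i))\to\bigoplus_{p\mid N}H^2(\Q_p,\F_\ell(i))$ is injective.
\item The map $H^1(\Z[1/N\ell],\F_\ell(i))\to\bigoplus_{p\mid N}H^1(I_p,\F_\ell(i))^{\varphi_p=1}$ is surjective, and its kernel is a line. This line is spanned by the Kummer class of $\ell$ if $i=1$, and by a character ramified at $\ell$ if $i=0$. It maps isomorphically to $H^1(\Q_\ell,\F_\ell(-1))$ if $i=-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h^j:=\dim H^j(\Z[1/\ell],\F_\ell(i))$. The Euler characteristic formula gives $h^1-h^2=1$. For $i=1,0$ we have $h^1=1$ by Kummer theory and the Kronecker--Weber theorem. For $i=-1$, Herbrand's theorem and $B_2=1/6$ show that $H^1$ injects into $H^1(\Q_\ell,\F_\ell(-1))$, which is a line because $\ell\geq5$. So $h^1=1$ and $h^2=0$ in each case. Now apply the localization sequence for $\Z[1/\ell]\subset\Z[1/N\ell]$.
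\end{proof}

We regard the divisors of $N$ as a group under multiplication modulo squares. We consider graded $\Z_\ell$-algebras $A=\bigoplus A_{k,\delta}$, and call $k\in\Z$ the \emph{weight} and $\delta$ the \emph{parity}. We abbreviate $A_{k,1}$ to $A_k$. We require $A$ to be finitely generated over $A_0$, and $A_0$ to be complete noetherian local with residue field $\F_\ell$. We also require that the maximal ideal of $A_0$ and the other graded pieces together form an ideal $\fM$. Each graded piece is then a finite $A_0$-module. Angle brackets, as in $\Z_\ell\langle x,y\rangle$, denote the free algebra of this kind on homogeneous variables. It is the polynomial ring tensored with the completion of its part of degree $(0,1)$.

For a column vector $w=(x,y)^t$, let $\mathsf N(w):=\mat{-xy}{x^2}{-y^2}{xy}$. This is the matrix of $v\mapsto\det(w,v)w$.

\begin{defn}
A \emph{deformation} over $A$ consists of a continuous homomorphism $\rho=\mat abcd:G\to\GL_2(A)$, with $a,d\in A_0$, $b\in A_2$ and $c\in A_{-2}$, and of vectors $w_p=(x_p,y_p)^t\in A_{1,p}\oplus A_{-1,p}$ for $p\mid N$, such that
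\begin{enumerate}
\item $\rho\equiv\diag(\omega,1)$ modulo $\fM$, $\det\rho=\chi$, and $\rho=\diag(\chi,1)$ on $\Delta$;
\item $c$ vanishes on $G_\ell$;
\item $\rho(\sigma_p)=1+\mathsf N(w_p)$ and $\rho(\varphi_p)w_p=\e_pp\,w_p$ for all $p\mid N$.
\end{enumerate}
\end{defn}

The group $G$ is topologically finitely generated, and the conditions are closed and homogeneous. So there is a universal deformation, over a graded ring $R$. Put $\psi:=a/\chi$, which restricts to a character of $G_\ell$, and $T:=\psi(\gamma)-1$. This makes $R$ an algebra over $\Lambda:=\Z_\ell[[T]]$. Modulo $T$ the character $\psi|_{G_\ell}$ is unramified, so $b|_{I_\ell}$ is a Kummer class. Let $\beta\in R_2$ be a lift of its valuation. Put
\[
P:=\Lambda\langle\beta,\ x_p,y_p\ (p\mid N)\rangle .
\]

\begin{prop}\label{prop:pres}
The map $P\to R$ is surjective. Let $F_p$ be a graded lift of $\rho(\varphi_p)$ to $P$ with determinant $p$, and define $f_p\in P_{1,p}$ and $e_p\in P_{-1,p}$ by
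\[
(F_p-\e_pp)w_p=(pf_p,\ e_p)^t .
\]
Then $R=P/(f_p,e_p:p\mid N)$.
\end{prop}
\begin{proof}
A homogeneous tangent vector on which $T$, $\beta$ and all $w_p$ vanish is a cocycle with values in some $\F_\ell(i)$ that vanishes on $\Delta$. Its class is zero by Lemma \ref{lem:coh}(2), and a coboundary vanishing on $\Delta$ is zero. This gives the surjectivity.

Let $\mathfrak J$ be the kernel, and put $P':=P/((f,e)+\fM\mathfrak J)$. Let $\mathfrak J'$ be the kernel of $P'\to R$. Over $P'$ we have $F_p\mathsf N(w_p)F_p^{-1}=p^{-1}\mathsf N(F_pw_p)=p\mathsf N(w_p)$. So $F_p$ and $1+\mathsf N(w_p)$ define a lift of $\rho|_{G_p}$.

The obstruction to a graded lift of $\rho$ with determinant $\chi$ lies in the $H^2$ of $\mathfrak J'_2(1)\oplus\mathfrak J'_0\oplus\mathfrak J'_{-2}(-1)$. It vanishes by Lemma \ref{lem:coh}(1). After conjugation the lift is diagonal on $\Delta$. By Lemma \ref{lem:coh}(2) we can change it by a cocycle so that $\sigma_p\mapsto1+\mathsf N(w_p)$ for all $p$, so that $c$ vanishes on $G_\ell$, and so that $T$ and $\beta$ take their given values in $P'$. The image of $\varphi_p$ is then congruent to $F_p$ modulo $\mathfrak J'$, and $\mathfrak J'w_p=0$. Hence we have a deformation over $P'$. It gives a surjective section $R\to P'$, so $\mathfrak J'=0$. We conclude by Nakayama's lemma.
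\end{proof}

It follows that $R_2$ and $R_{-2}$ are spanned over $R_0$ by the values of $b$ and $c$. It also follows that $R_0$ is topologically generated by the values of $a$, because $b(g)c(h)=a(gh)-a(g)a(h)$. Averaging over $\Delta$ shows that $R_0$ is topologically generated by traces.

Consider pseudo-characters unramified outside $N\ell$ that lift $\omega+1$, have determinant $\chi$, and are sums of two characters on $G_\ell$. By a theorem of Pan \cite[Theorem 5.1.2]{Pa22}, which builds on \cite{SW99}, their universal ring is finite over $\Lambda$. Therefore
\begin{equation}\label{eq:finite}
R_0\text{ is finite over }\Lambda .
\end{equation}

We call a prime $\fp$ of $R_0$ \emph{reducible} if it contains $R_2R_{-2}$. Then $\psi$ is a character modulo $\fp$, unramified outside $\ell$. Hence
\begin{equation}\label{eq:red}
\psi(\varphi_p)\equiv(1+T)^{s_p}\pmod\fp,\qquad s_p:=\log p/\log(1+\ell)\neq0\qquad(p\mid N).
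\end{equation}
If $\fp$ is irreducible, then $R_\fp$ has a unit of weight $2$ and parity $1$.

Let $K$ be the Koszul complex over $P$ on the $f_p$ and $e_p$. Its generators $\xi_p$ and $\eta_p$ have the weights and parities of $x_p$ and $y_p$.

\begin{prop}\label{prop:free}
Let $\delta>1$ and $-2\leq k\leq0$.
\begin{enumerate}
\item The complex $K_{k,\delta}$ is a resolution of $R_{k,\delta}$, and $R_{k,\delta}$ is finite free over $\Lambda$.
\item There are perfect pairings $R_{k,\delta}\times R_{-2-k,\delta}\to\Lambda$. Multiplication by a homogeneous element of $P$, between pieces in this range, is self-adjoint for them.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\fn$ be the maximal ideal of $P_0$. The zero set of $\fn P$ is the union of those of $\mathfrak x:=(\ell,T,\beta,x)$ and $\mathfrak y:=(\ell,T,y)$, and $\mathfrak x+\mathfrak y=\fM$.

The local cohomology of $P$ along $\mathfrak y$ is spanned by monomials in which every $y_p$ has negative exponent. Consider such a monomial in a term of $K$, of parity $\delta$. Its factor $x_p^ay_p^{-b}\xi_p^i\eta_p^j$ has weight $a+b+i-j\geq0$, and this weight is odd if $p\mid\delta$. So the total weight is positive. In the same way, the weights along $\mathfrak x$ are less than $-2$. The Mayer--Vietoris triangle now gives, term by term,
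\[
\RG_\fn(K_{k,\delta})\simeq\RG_\fM(K)_{k,\delta}[1].
\]
Since $P$ is regular of dimension $2n+3$ at $\fM$, the non-zero terms of $K_{k,\delta}$ have depth $2n+2$. Tensor $K_{k,\delta}$ with the Koszul complex on $(\ell,T)$. The result has length $2n+2$, and its homology has finite length by \eqref{eq:finite}. By the acyclicity lemma of Peskine and Szpiro it has homology only in degree $0$. This proves (1).

The complex $K$ is self-dual, and its top generator has degree $(0,1)$. The generator $d\beta\prod dx_p\,dy_p$ of the canonical module of $P$ has degree $(2,1)$. So graded local duality identifies $H^2_\fn(R_{k,\delta})=H^3(\RG_\fM K)_{k,\delta}$ with the Pontryagin dual of $R_{-2-k,\delta}$, compatibly with multiplication. Local duality over $\Lambda$ gives (2).
\end{proof}

\section{Shimura curves and supersingular points in Hida families}\label{sec:hida}
For $\delta\mid N$, consider the quaternion algebra over $\Q$ whose finite ramified primes are those dividing $\delta$. Take Eichler level $N/\delta$ away from $\ell$. At $\ell$ take the group of $\mat abcd\in\GL_2(\Z_\ell)$ with $c\equiv0$ and $(a/d)^{\ell-1}\equiv1$ modulo $\ell^{i+1}$. If $\nu(\delta)$ is even, this gives a geometrically connected curve $X_i^\delta$ over $\Q$, which we compactify when $\delta=1$. If $\nu(\delta)$ is odd, it gives a finite set $X_i^\delta$.

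Consider the $\ell$-adic Tate module of the Jacobian in the first case, and $\Z_\ell[X_i^\delta]$ in the second. Let $H_i(\delta)$ be the direct summand on which $U-1$ and the $T_v-v-1$ (for $v\nmid N\ell$) are topologically nilpotent, and on which $W_p$ acts by $\e_p$ for $p\mid\delta$ and by $-\e_p$ for $p\mid N/\delta$. Here $U:=U_\ell$. Put $H(\delta):=\varprojlim H_i(\delta)$. For $\nu(\delta)$ even this is a $G$-module. A superscript $-$ or $+$ denotes the part of a module on which $\Delta$ acts by $\chi$ or by $1$.

These are the usual ordinary towers, twisted to have trivial central character. We recall the following facts from Hida theory \cite{Hi86,Hi88,Wi88}, \cite[\S4]{Oh95}; see also \cite{LV11}.\footnote{They need no hypothesis on the residual representation. The stabilizers of elliptic and supersingular points have order prime to $\ell$, and $U$ acts by $\ell$ on degrees and on the homology of the curves in degrees $0$ and $2$.}
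\begin{enumerate}[(H1)]
\item The diamond operators make $H(\delta)$ a finite free $\Lambda$-module, whose quotient by $(1+T)^{\ell^i}-1$ is $H_i(\delta)$. Twist the Weil pairings, or the diagonal pairings weighted by stabilizers, by $W_\ell U^i$. They then give a perfect $\Lambda$-bilinear pairing on $H(\delta)$ for which the Hecke operators are self-adjoint.
\item The $\Lambda$-algebra $\T$ generated by $U$ and the $T_v$ on $H(1)$ is reduced. Put $\cK:=\T\otimes\Frac\Lambda$. Then $V:=H(1)\otimes\Frac\Lambda$ is free of rank $2$ over $\cK$. It is absolutely irreducible on each factor, its determinant is $\chi$, and Frobenius at $v$ has trace $T_v$. The line $V^-$ is stable under $G_\ell$, which acts on it by $\chi\psi$ with $\psi(\gamma)=1+T$ and $\psi(\varphi_\ell)=U^{-1}$. For $p\mid N$, the operator $\sigma_p-1$ is nilpotent and $\varphi_p$ acts on its image by $\e_pp$.
\item Let $\cK_\delta$ be the product of the factors of $\cK$ on which $\sigma_p\neq1$ for all $p\mid\delta$. By the Jacquet--Langlands correspondence, $H(\delta)\otimes\Frac\Lambda$ is isomorphic to $\cK_\delta$ for $\nu(\delta)$ odd, and to $V\otimes_\cK\cK_\delta$ for $\nu(\delta)$ even.
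\end{enumerate}
We allow $\T=0$. The modules $H(\delta)$ are linked by bad reduction, as in \cite[\S\S2--4]{R90}.

\begin{lem}\label{lem:mono}
Let $p\mid N/\delta$.
\begin{enumerate}
\item If $\nu(\delta)$ is even, then $H(\delta p)\simeq(\sigma_p-1)H(\delta)$ as $\T$-modules.
\item If $\nu(\delta)$ is odd, there is a $\T$-linear map $j:H(\delta)\to H(\delta p)$, with adjoint $j^*$, such that
\[
\sigma_p-1=\pm jj^*\quad\text{and}\quad(\varphi_p-\e_p)H(\delta p)\subset jH(\delta)\subset\ker(\sigma_p-1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The Tate module of a Jacobian with semistable reduction at $p$ surjects onto the first homology $Y$ of the dual graph, with coefficients in $\Z_\ell$. Up to sign, $\langle(\sigma_p-1)v,v'\rangle$ is the monodromy pairing of the images of $v$ and $v'$, and this pairing is non-degenerate \cite{Gr72}.

In (1), $Y$ is the group of divisors of degree $0$ on the set $X_i^{\delta p}$ of supersingular points \cite{R90,Bu97}. The degree condition is automatic on the ordinary part.

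In (2), the \v Cerednik--Drinfeld theorem \cite{BC91} shows that the reduction is purely toric and that $X_i^\delta$ is the set of edges of the graph. So $Y$ is the $p$-new part of $\Z_\ell[X_i^\delta]$, a saturated submodule with the induced pairing. Let $j^*$ be the resulting map. The image of $j$ is the toric part of the Tate module, and $\varphi_p$ acts on the quotient by $\e_p$.

These constructions commute with the correspondences away from $p$ and with push-forward in the tower, so they pass to the limit.
\end{proof}

\begin{lem}\label{lem:one}
The $\T$-module $H(1)^-$ is free of rank one.
\end{lem}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\T$. By (H1) and (H2), it suffices to show that $H_0(1)^-/\mathfrak m$ has dimension at most $1$. The ordinary part of the formal group of the N\'eron model of $J_0(N\ell)$ at $\ell$ is multiplicative, and $H_0(1)^-$ is the corresponding summand of its Tate module. So the dimension in question is that of the space of regular differentials on $X_0(N\ell)_{\F_\ell}$ that are killed by $\mathfrak m$ and have the given signs.

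Since $U$ is invertible on this space, such a differential is determined by its $q$-expansion $\sum a_mq^m$ \cite[proof of Lemma 2.2]{Wi95}. Restrict it to the component of $\infty$ and multiply by the Hasse invariant. This gives a cusp form of weight $\ell+1$ and level $N$ with the same $q$-expansion, which is an eigenvector for every $W_p$. If $a_1=0$, then $a_m=0$ for all $m$ prime to $N$. A cusp form in characteristic $\ell\nmid N$ with this property which is an eigenvector for every $W_p$ is zero \cite[\S2.1]{Oh14}.
\end{proof}

Next we map $R$ to the automorphic side. Choose a basis of $V$ consisting of a generator of $H(1)^-$ and a vector in $V^+$. On each factor of $\cK$ where $\sigma_p\neq1$, write $\sigma_p-1=n_p\mathsf N(v_p)$, and adjoin a formal square root of $n_p$ of degree $(0,p)$. On the other factors put $\sqrt{n_p}=0$. Take a variable $t$ of weight $1$. Let $\cA$ be the $\cK$-algebra generated by $t^{\pm2}$ and the $t\sqrt{n_p}$. Then $\cA_{k,\delta}$ is free of rank one over $\cK_\delta$ when $k\equiv\nu(\delta)\pmod2$.

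Conjugate the representation by $\diag(t,t^{-1})$, and put $w_p:=\sqrt{n_p}\diag(t,t^{-1})v_p$. Let $A\subset\cA$ be the $\T$-algebra generated by the entries of the representation and of the $w_p$. By (H2) and the trace identities above, $A_0=\T$ and we have a deformation over $A$. It defines a surjection $R\to A$.

\begin{prop}\label{prop:inj}
For $\delta>1$ and $-2\leq k\leq0$, we have $R_{k,\delta}\simeq A_{k,\delta}$.
\end{prop}
\begin{proof}
We may assume $k\equiv\nu(\delta)\pmod 2$. Since $V$ is irreducible, $A_{k,\delta}$ spans $\cA_{k,\delta}$. By Proposition \ref{prop:free}, it suffices to show that one fiber of $R_{k,\delta}$ over $\Lambda$ has dimension at most $\dim\cK_\delta$. Send $1+T$ to a root of unity $\zeta\in\overline\Q_\ell$ of $\ell$-power order with $\zeta^{s_p}\neq1$ for all $p\mid N$. Let $B$ be a local factor of $R_0\otimes_\Lambda\overline\Q_\ell$ with $R_{k,\delta}\otimes_{R_0}B\neq0$.

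The determinant of $\rho(\varphi_p)-\e_pp$ kills $w_p$. So in the residue field of $B$ we have
\begin{equation}\label{eq:new}
\tr\rho(\varphi_p)=\e_p(p+1)\qquad\text{for }p\mid\delta .
\end{equation}
By \eqref{eq:red}, the trace at a reducible point is $p\zeta^{s_p}+\zeta^{-s_p}$, which is different. So the point is irreducible, and we obtain a representation $\rho_B:G\to\GL_2(B)$.

Let $\rho_0$ be its reduction to $\overline\Q_\ell$. After a twist of finite order, $\rho_0$ is ordinary at $\ell$, its determinant is $\chi$ times a character of finite order, and its residual semisimplification is $\omega\oplus1$. By the main theorem of Skinner and Wiles \cite{SW99}, an irreducible representation with these properties comes from a newform of weight two. By \eqref{eq:new} and the Weil bound, this form is Steinberg at the primes of $\delta$; in particular it does not have complex multiplication. By local-global compatibility, $\rho_0$ occurs in the fiber of $H(\delta)$ at $\zeta$. Thus there are at most $\dim\cK_\delta$ factors $B$.

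The ring $B$ is generated by traces. So a non-zero tangent vector of $B$ gives a non-zero class in $H^1(\Q,\operatorname{ad}^0\rho_0)$. This class is de Rham at $\ell$, because the deformation is ordinary with fixed characters on inertia. As $\rho_0$ is generic at every prime, the class lies in the Bloch--Kato group $H^1_f$. That group vanishes for newforms without complex multiplication, by Newton and Thorne \cite[Theorem B]{NT23}. Hence $B$ is a field.

Finally, $\rho_B(\varphi_p)\neq\e_pp$ because its determinant is $p$. So in $R\otimes_{R_0}B$, one of $x_p$ and $y_p$ is a multiple of the other. Since there is a unit of weight $2$, the module $R_{k,\delta}\otimes_{R_0}B$ is cyclic.
\end{proof}

\begin{thm}\label{thm:structure}
Let $\delta>1$. As Hecke modules,
\[
H(\delta)\simeq R_{-1,\delta}\quad\text{if $\nu(\delta)$ is odd},\qquad H(\delta)\simeq R_{0,\delta}\oplus R_{-2,\delta}\quad\text{if $\nu(\delta)$ is even}.
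\]
In the second case, $G$ acts on column vectors through the universal representation $\rho$.
\end{thm}
\begin{proof}
We replace $R$ by $A$ and use induction on $\nu(\delta)$. Two lattices that are free over $\Lambda$ are equal if they agree at every prime $\fp$ of $\T$ of height one. There are two kinds of such primes.
\begin{enumerate}[(i)]
\item $\fp$ is irreducible. Then $A_\fp$ has a unit $z$ of degree $(2,1)$.
\item $\fp$ is reducible. Then $a(\varphi_p)-\e_pp\notin\fp$ for all $p\mid N$, and hence $x_p\in b(\varphi_p)y_p\T_\fp$.
\end{enumerate}
Indeed, if (ii) failed then \eqref{eq:red} would give $(1+T)^{\ell^i}-1\in\fp$ for some $i$. By (H1), $\fp$ would come from a cusp form of weight two, whose representation is irreducible. We will also use the identity
\[
A_{k,\delta p}=x_pA_{k-1,\delta}+y_pA_{k+1,\delta}\qquad(p\mid N/\delta).
\]

First, let $\delta=p$ be prime. By the choice of basis, $H(1)=\T\oplus H(1)^+\subset\cA_0\oplus\cA_{-2}$. Lemma \ref{lem:mono}(1) gives
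\[
H(p)\simeq\det(w_p,H(1))=y_p\T+x_pH(1)^+ .
\]
In case (i) we have $H(1)^+_\fp=z^{-1}\T_\fp$, so this agrees with $A_{-1,p}$ at $\fp$. In case (ii) both modules become $y_p\T_\fp$.

Next, suppose that the theorem holds for $\delta$ with $\nu(\delta)$ even. The same lemma gives $H(\delta p)\simeq y_pA_{0,\delta}+x_pA_{-2,\delta}=A_{-1,\delta p}$.

Finally, suppose that $\nu(\delta)$ is odd and $H(\delta)=X:=A_{-1,\delta}$. Put $L:=H(\delta p)$ and $L':=A_{0,\delta p}\oplus A_{-2,\delta p}$. By (H3) and Lemma \ref{lem:mono}(2), we can embed $L$ in $\cA_{0,\delta p}\oplus\cA_{-2,\delta p}$ so that $j(m)=mw_p$.

The pairing of Proposition \ref{prop:free} on $X$ has the form $\tau(mm')$ for a functional $\tau:\cA_{-2}\to\Frac\Lambda$. Since $x_p$ and $y_p$ are self-adjoint, $L'$ is self-dual for $\tau(\det(v,v'))$. The pairing (H1) on $X$ has the form $\tau(hmm')$ with $h\in\cK_\delta$. Both pairings are perfect, so $hX=X$. The pairing (H1) on $L$ is Galois equivariant, so it has the form $\tau(h'\det(v,v'))$. Then $jj^*=(h'/h)\mathsf N(w_p)$, and Lemma \ref{lem:mono}(2) forces $h'=\pm h$ on $\cK_{\delta p}$.

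We now localize at $\fp$. In case (i), $L'^+=y_pX+z^{-1}x_pX$ and $L'^-=zL'^+$. Hence $hL'=L'$, so $L$ and $L'$ are self-dual for the same pairing. Since $L$ contains $Xw_p$ and $L^-=zL^+$, we have $L\supset L'$. Therefore $L=L'$.

In case (ii), $L'^+=y_pX\subset L^+$. Conversely, let $v\in L^+$. Then $(\varphi_p-\e_p)v\in Xw_p$, and so $(d(\varphi_p)-\e_p)v\in y_pX$. On $\cK_{\delta p}$ we have $d(\varphi_p)-\e_p=\e_pp-a(\varphi_p)$, which is a unit at $\fp$. Thus $L^+=L'^+=hL'^+$. Taking duals gives $L^-=L'^-$.
\end{proof}

\section{The Tate module of $J_0^D(M)$}\label{sec:tate}
We return to the notation of the introduction, and put $J:=J_0^D(M)$. Let $\cT$ be the summand of the $\ell$-adic Tate module of $J$ on which the $T_v-v-1$ are topologically nilpotent and the $W_p$ act as prescribed by $\Omega$. The newforms that contribute to $\cT$ have residual representation $\omega\oplus1$. So they are ordinary at $\ell$ with $a_\ell\equiv1$.

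If $\ell\mid D$ and $\ell\notin S$, it follows that $\cT=0$. Also $E=0$, since no variable has index $\ell$. Theorem \ref{thm:main} is then trivial, and we exclude this case.

\subsection{The prime $\ell$ in the level}
\begin{lem}\label{lem:old}
Suppose that $\ell\nmid DM$. Let $\cT'$ be the summand of the Tate module of $J_0^D(M\ell)$ defined by the same conditions as $\cT$. Let $H:=H(D)/T\subset\cT'$, and let $H_{\mathrm{old}}$ be its $\ell$-old sublattice.
\begin{enumerate}
\item There is a Galois and Hecke equivariant map $\pi:H\to\cT$, injective on $H_{\mathrm{old}}$ and zero on the $\ell$-new part, with $\cT^-=\pi(H^-)$ and $\cT^+=(U-1)^{-1}\pi(H_{\mathrm{old}}^+)$.
\item The eigenspaces of $W_\ell$ on $\cT'$ for $+1$ and $-1$ are isomorphic to $\cT$ and $H$, respectively.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U$ act on $\cT$ as the unit root of $X^2-T_\ell X+\ell$. Let $\pi_1,\pi_2$ be the degeneracy maps, numbered so that $\iota:=U\pi_1^*-\pi_2^*$ commutes with $U$. Then $\iota$ maps $\cT$ to $H_{\mathrm{old}}$. Its adjoint for the perfect pairing $\langle h,W_\ell h'\rangle$ on $H$ is $\pi:=U\pi_{2*}-\pi_{1*}$. We have
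\[
\pi\iota=(U^2-1)(U-\ell/U),
\]
and $U-1$ is injective on $\cT$ by the Weil bound.

On one component of $X_0^D(M\ell)_{\F_\ell}$, the map $\pi_1$ is an isomorphism and $\pi_2$ is Frobenius. Pull-back by Frobenius kills $J(\overline\F_\ell)[\ell]$. Restricting line bundles to this component, we see that a point of $\cT/\ell$ killed by $\iota$ reduces to zero. It therefore lies in $\cT^-/\ell$. Hence $\iota(\cT^+)=H^+_{\mathrm{old}}$, and by duality $\pi(H^-)=\cT^-$. This proves (1).

For (2), note that a sublattice of full rank on which the Weil pairing is perfect is the whole lattice. The $+1$ eigenspace is $\ell$-old, and the composite of $\pi_1^*+\pi_2^*$ with its adjoint is the unit $2(\ell+1+T_\ell)$. This settles the first case. On $H$ we have $\langle h,h'\rangle=\langle h,W_\ell\mu h'\rangle$ with $\mu:=(\ell-1)/(U-\ell/U)$, as one checks on the old and new parts. So $\langle(1-W_\ell)h,(1-W_\ell)h'\rangle=\langle h,W_\ell\,2(\mu-1)h'\rangle$. This pairing is perfect because $\mu\equiv-1$.
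\end{proof}

By (2), the case $\ell\mid M$, $\ell\notin S$ reduces to the case $\ell\nmid DM$. So from now on, either $\ell\nmid DM$ or $\ell\in S$.

\subsection{A reciprocity law}
Let $P^{\mathrm{ev}}$ be the part of $P/T$ of parity $1$, and let $\fa$ be its ideal generated by the non-constant monomials. Let $I\subset\fa$ be generated by $x_pf_p$, $y_pf_p$, $x_pe_p$ and $y_pe_p$ for $p\mid N$. Then $\rho$ modulo $T$ is defined over $P^{\mathrm{ev}}/I$, and it is $\diag(\chi,1)$ modulo $\fa$. Let $u\in P_0/T$ be a lift of $\psi(\varphi_\ell)$.

\begin{lem}\label{lem:rec}
We have $(u-1)\beta+\sum_{p\in S,\,p\neq\ell}x_pf_p\in\fa I$.
\end{lem}
\begin{proof}
Consider the obstruction to lifting $\rho$ to $P^{\mathrm{ev}}/\fa I$. Its component of weight $2$ lies in $H^2(\Z[1/N\ell],Z(1))$, where $Z:=(I/\fa I)_2$ has trivial Galois action. The sum of its local invariants is zero.

For $p\mid N\ell$ we have $H^2(\Q_p,Z(1))=H^1(\F_p,H^1(\Q_p^{\mathrm{ur}},Z(1)))$. So, up to a sign independent of $p$, the invariant is found as follows. Lift $\rho$ on inertia, subtract this lift from its conjugate under a lift of Frobenius, and take the valuation of the upper right entry.

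For $p\mid N$ we use $1+\mathsf N(w_p)$ and $F_p$. The conjugate sends $\sigma_p$ to $1+p^{-2}\mathsf N(F_pw_p)$, so the invariant is $(\e_px_p+f_p)^2-x_p^2$. Since $f_p\equiv(1-\e_p)x_p$ modulo $\fa x_p+\fa y_p$, this equals $(1+\e_p)x_pf_p$ in $Z$.

At $\ell$ we use upper triangular lifts. Lift $\psi$ to the unramified character with value $u$ at $\varphi_\ell$, and lift $b|_{I_\ell}$ to a Kummer class of valuation $\beta$. The invariant is $(u^2-1)\beta$. In particular $(u-1)\beta\in I$, and the invariant equals $2(u-1)\beta$ in $Z$.
\end{proof}

If $\ell\nmid DM$, put $P^\circ:=P/(T,\beta)$. If $\ell\in S$, put $P^\circ:=P[x_\ell]/(T,x_\ell^2-\beta)$, where $x_\ell$ has weight $1$ and a new parity $\ell$, and put $f_\ell:=(u-1)x_\ell$. Let $C$ be the Koszul complex over $P^\circ$ on all the $f_p$ and $e_p$, and let $R^\circ:=H_0(C)$. Writing out the relation in Lemma \ref{lem:rec} gives a cycle $s\in C$ of homological degree $1$, weight $2$ and parity $1$. If $\ell\in S$, the coefficient of $\xi_\ell$ in $s$ is $x_\ell$.

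We record one observation. At the reducible prime of $(R_0/T)[1/\ell]$ we have $d(\varphi_p)=1$, so $y_p\in R_{-2}x_p$ locally. Since the $y_p^2$ span $R_{-2}$, Nakayama's lemma shows that all $y_p$ vanish there. Hence
\begin{equation}\label{eq:irr}
R^\circ_{k,D}[1/\ell]\text{ is supported at irreducible primes for }k\leq0 .
\end{equation}

\begin{prop}\label{prop:tate}
There is an isomorphism of Galois modules $\cT[1/\ell]\simeq(R^\circ_{0,D}\oplus R^\circ_{-2,D})[1/\ell]$ with the following properties.
\begin{enumerate}
\item $\cT^-$ is the quotient of $R^\circ_{0,D}$ by its torsion.
\item Multiplication by $s$ is an isomorphism $R^\circ_{-2,D}[1/\ell]\to H_1(C)_{0,D}[1/\ell]$, and it identifies $\cT^+$ with $H_1(C)_{0,D}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Proposition \ref{prop:free}(1) and Theorem \ref{thm:structure} modulo $T$.

First, assume that $\ell\nmid DM$, and let $H:=H(D)/T$. Then $C_{0,D}$ is quasi-isomorphic to $[\beta:H^+\to H^-]$. After inverting $\ell$, the map $\beta$ vanishes on the old part because $(U-1)\beta=0$. It is bijective on the new part by Tate's uniformization. Together with \eqref{eq:irr}, this shows that $(R^\circ_{0,D}\oplus R^\circ_{-2,D})[1/\ell]$ is the old part of $H[1/\ell]$. It also shows that $H_1(C)_{0,D}=H^+_{\mathrm{old}}$. By Lemma \ref{lem:rec}, the class of $sm$ corresponds to $(1-U^{-1})m$. Now apply Lemma \ref{lem:old}(1).

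Next, assume that $\ell\mid M$. Then $\cT=H(D)/T$ by Lemma \ref{lem:old}(2). The complex $C_{0,D}$ is quasi-isomorphic to $[x_\ell\xi_\ell\cT^+\to\cT^-]$, whose differential $(u-1)\beta$ is zero. The assertions follow.

Finally, assume that $\ell\mid D$, and let $H:=H(D/\ell)/T$. Then $C_{0,D}$ is quasi-isomorphic to $[\xi_\ell H\to x_\ell H]$, with differential $U^{-1}-1$. Its kernel is the $\ell$-new sublattice $Y$ of $H$. Since $H$ is self-dual, its cokernel modulo torsion is the dual lattice $Y^\vee$.

By the \v Cerednik--Drinfeld theorem, $Y$ is our summand of the character group of $J$ at $\ell$. So $\cT^-\simeq Y^\vee$ and $\cT^+\simeq Y$, and up to sign the valuation $\beta:\cT^+\to\cT^-$ of $b|_{I_\ell}$ is the natural map $Y\to Y^\vee$ \cite{Gr72}. By \eqref{eq:irr}, the two Galois modules in the statement are sums of the same irreducible representations, each occurring once. We scale an isomorphism between them so that it gives the identification of $\cT^-$ just found. Then $\cT^+=x_\ell\beta^{-1}Y$. Since the coefficient of $\xi_\ell$ in $s\,x_\ell m$ is $\beta m$, we get (2).
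\end{proof}

\subsection{Pfaffians}\label{sec:pf}
For $q\mid N$ with $q\notin S$, the coefficient of $x_q$ in $f_q$ is a unit. We use these equations to eliminate the $x_q$. So we may replace $P^\circ$ by
\[
Q:=\Z_\ell\langle x_p\ (p\in S),\ y_r\ (r\mid N)\rangle,
\]
and $C$ by the Koszul complex over $Q$ on the $f_p$ ($p\in S$) and the $e_r$ ($r\mid N$). If $S$ is empty, then $Q_{0,D}=0$, so $\cT$ and $E$ both vanish. We assume that $S$ is not empty.

Put $\fb:=(x_p^2,x_py_p:p\in S)\subset Q$, and write $I$ also for the ideal that $I$ generates in $Q$. The ideal $\fb$ contains every non-constant monomial of parity $1$ and weight at least $0$. Hence it contains $f_p$ for $p\in S$, and $x_q$ for $q\notin S$.

\begin{lem}\label{lem:alt}
After a change of the basis $\xi_p$ of $C$, we have $s=\sum_{p\in S}x_p\xi_p$ and $\partial\xi_p=\sum_{q\in S}\mathbf A_{pq}x_q$. Here $\mathbf A$ is an alternating matrix with $\mathbf A_{pq}\in Q_{0,pq}$, and
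\[
\sum_q\mathbf A_{pq}x_q\equiv f_p\pmod{\fb^2+x_pI}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:rec}, $\sum_{p\in S}x_pf_p$ is an element of $\fa I$ of weight $2$. So it is a sum of terms $x_p\cdot hf_p$ with $h\in\fb$ and terms $x_p\cdot x_pi$ with $i\in I$. Subtract the second factors from $f_p$. They lie in $\fM\cdot(f,e)$, so this is a change of basis. The new elements $f'_p$ satisfy $\sum x_pf'_p=0$. Since the $x_p$ form a regular sequence, $f'=\mathbf Ax$ with $\mathbf A$ alternating and homogeneous.
\end{proof}

\begin{prop}\label{prop:pf}
\begin{enumerate}
\item The torsion of $R^\circ_{0,D}$ is generated by $\Pf(\mathbf A)$ if $\Omega=\emptyset$. Otherwise it is zero.
\item The group $H_1(C)_{0,D}/sR^\circ_{-2,D}$ is zero unless $\Omega=\{q\}$ with $q\neq\ell$. In that case it is generated by a class $\vartheta$ with $x_p\vartheta=\pm y_q\Pf(\mathbf A^{(p)})s$ in $H_1(C)$ for all $p\in S$.
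\end{enumerate}
\end{prop}
\begin{proof}
Let $z$ be a variable of homological degree $2$, weight $2$ and parity $1$. Give $\widetilde C:=C[z,z^{-1}]$ the differential $\partial+z^{-1}s$. Put $C':=z^{-1}C[z^{-1}]$ and $C'':=\widetilde C/C'$. Then $H_0(C'')_{0,D}=R^\circ_{0,D}$. The group in (2) is $H_1(C'')_{0,D}$, and it is finite by Proposition \ref{prop:tate}.

First, we compute the homology of $\widetilde C$. Let $\partial_p$ be contraction against $\xi_p$, and write $\partial=\partial_\xi+\partial_\eta$. The operator $\kappa:=\sum_{p<q}\mathbf A_{pq}\partial_p\partial_q$ satisfies $[\kappa,s]=\partial_\xi$. So the automorphism
\[
\exp(z\kappa)=\prod_{p<q}(1+z\mathbf A_{pq}\partial_p\partial_q)
\]
conjugates $z^{-1}s+\partial_\eta$ to the differential of $\widetilde C$. Multiplication by $s$ is exact except in the top degree in $\xi$, where its cokernel is $Q/(x)=\Z_\ell[y]$. Hence $\widetilde C$ is quasi-isomorphic to the complex with basis $\xi_S\,y^a\eta^jz^m$ and differential $\eta_r\mapsto(1-\e_rr)y_r$. Here $\xi_S:=\prod_{p\in S}\xi_p$, and the $x_p$ act by zero. Such a monomial has parity $D$ if and only if
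\[
\Omega=\{r:a_r+j_r\text{ is odd}\}.
\]
If its weight is $k$, its homological degree is $k+|a|+2|j|$. We deduce:
\begin{itemize}
\item $H_i(\widetilde C)_{k,D}=0$ for $i<k$;
\item $H_k(\widetilde C)_{k,D}$ is $\Z_\ell$ if $\Omega=\emptyset$, generated by $\exp(z\kappa)\xi_Sz^m$, and is zero otherwise;
\item $H_{k+1}(\widetilde C)_{k,D}$ is generated by $\exp(z\kappa)y_q\xi_Sz^m$ if $\Omega=\{q\}$ with $q\neq\ell$, and is zero otherwise.
\end{itemize}

Next, we claim that $H_i(C')_{0,D}$ is torsion-free for $i\geq-1$. We count weights as in Proposition \ref{prop:free}, in parity $D$. The local cohomology of the terms of $C$ along $(x)$ has weights at most $0$. Along $(y)$ it has positive weights. Therefore
\[
\RG_{(x)}(C')_{0,D}=0,\qquad\RG_{(y)}(C'')_{0,D}=0,\qquad\RG_{(x)}(\widetilde C)=\widetilde C .
\]
The last two identities give $\RG_{(\ell,y)}(C')_{0,D}=\RG_\fM(\widetilde C)_{0,D}$. Let $\fn$ be the maximal ideal of $Q_0$. The Mayer--Vietoris triangle for $(\ell,x)$ and $(\ell,y)$ now gives
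\[
\RG_\fn(C'_{0,D})\simeq\operatorname{Cone}\big(\RG_\fM C'\to\RG_\fM\widetilde C\big)_{0,D}\simeq\RG_\fM(C'')_{0,D}.
\]
The generators of $C$ match the variables of $Q$ in number, weight and parity. So graded local duality and the self-duality of $C$ identify $H^j_\fM(C'')_{0,D}$ with the Pontryagin dual of
\[
H_{j-1}(zC')_{0,D}=H_{j-3}(C')_{-2,D}.
\]
For $j\leq1$ this is $H_{j-3}(\widetilde C)_{-2,D}$, because $C''$ vanishes in negative degrees. It is therefore $\Z_\ell$ or $0$. Thus $H^j_\fn(C'_{0,D})$ is divisible for $j\leq1$.

By \eqref{eq:finite}, each homology group of $C'_{0,D}$ is finitely generated over $\Z_\ell$. Hence $\RG_\fn=\RG_{(\ell)}$ on this complex, and $H^j_\fn(C'_{0,D})$ surjects onto the torsion of $H_{-j}(C')_{0,D}$. A finite divisible group is zero, which proves the claim.

By the claim, every torsion class in $H_0(C'')_{0,D}$ or $H_1(C'')_{0,D}$ comes from $\widetilde C$. The image of a class of $\widetilde C$ in these groups is its coefficient of $z^0$. For the generator in degree $0$ this is $\pm\Pf(\mathbf A)$. It is killed by every $x_p$, so it is torsion by \eqref{eq:irr}. This proves (1).

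In degree $1$, let $\vartheta$ be the coefficient of $z^0$ in $\exp(z\kappa)y_q\xi_Sz^m$, where $m=(1-\#S)/2$. The boundary of $\exp(z\kappa)y_q\xi_{S\setminus\{p\}}z^{m+1}$ is $\pm x_p\exp(z\kappa)y_q\xi_Sz^m$. The coefficient of $z$ in this chain is $\pm y_q\Pf(\mathbf A^{(p)})$. Comparing coefficients of $z^0$ in its boundary proves (2).
\end{proof}

\section{The rational torsion subgroup}
In this section we define the symbols and prove the results stated in the introduction.

\subsection{The symbols}\label{sec:symbols}
For $q\in S$, let $\kappa_q:G\to\Z_\ell$ be the Kummer cocycle of $q$, normalized to vanish on $\Delta$. For $r\mid N$, let $c_r:G\to\Z_\ell/(1-\e_rr)$ be the continuous function such that
\[
c_r(gh)=c_r(g)\chi(h)+c_r(h),\qquad c_r|_{G_\ell}=0,\qquad c_r(\sigma_r)=-1,\qquad c_r(\sigma_p)=0\ \ (p\neq r).
\]
It is unique by Lemma \ref{lem:coh}. It exists because $(Q/(\fb+I))_{-2}=\bigoplus_r\Z_\ell/(1-\e_rr)\cdot y_r^2$, so we may take the coefficient of $y_r^2$ in $c$. Similarly $(Q/(\fb^2+I))_2=\bigoplus_q\Z_\ell x_q^2$, and a Kummer class is determined by its valuations. Thus
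\begin{equation}\label{eq:bc}
b\equiv\sum_q\kappa_qx_q^2\pmod{\fb^2+I},\qquad c\equiv\sum_rc_ry_r^2\pmod{\fb+I}.
\end{equation}
For $p\mid N$, we put $\lambda_{pq}:=\kappa_q(\varphi_p)/p$, and we let $\gamma_{pr}\in\Z_\ell$ be any lift of $c_r(\varphi_p)$. By \eqref{eq:bc},
\begin{equation}\label{eq:E}
R^\circ/\fb=\cE\quad\text{and}\quad(R^\circ/\fb)_{0,D}=E .
\end{equation}

Let $\cB$ be the part of $\fb/(\fb^2+I)$ of degree $(0,1)$. Using \eqref{eq:bc} to expand the generators of $I$, we find the following presentation. The $\Z_\ell$-module $\cB$ is generated by $x_qy_q$ and $x_q^2y_r^2$, for $q\in S$ and $r\neq q$. The relations are $(1-\e_rr)x_q^2y_r^2=0$ and
\begin{equation}\label{eq:B}
(1-p)x_py_p+\sum_{r\neq p}\gamma_{pr}x_p^2y_r^2=0,\qquad\sum_{q\neq p}\lambda_{pq}x_q^2y_p^2=0\qquad(p\in S,\ p\neq\ell).
\end{equation}
The function $\psi-1$ induces a continuous function $\alpha:G\to\cB$ that vanishes on $I_\ell$ and satisfies
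\begin{gather*}
\alpha(gh)=\alpha(g)+\alpha(h)+\chi(gh)^{-1}\sum_{q\neq r}\kappa_q(g)c_r(h)x_q^2y_r^2,\\
\alpha(\sigma_p)=-x_py_p\ \ (p\in S),\qquad\alpha(\sigma_r)=\frac12\sum_q\lambda_{rq}x_q^2y_r^2\ \ (r\notin S).
\end{gather*}
The last formula comes from $f_r=0$. These properties determine $\alpha$, because $\Q$ has no unramified extension. We define the triple symbols by the next proposition.

\begin{prop}\label{prop:theta}
There are $\theta_{pqr}\in\Z_\ell$, for distinct $p,q\in S$ and $r\mid N$ with $r\neq p,q$, such that $\theta_{pqr}=-\theta_{qpr}$ and, for every $p\in S$,
\[
\alpha(\varphi_p)\equiv-\sum_q\lambda_{qp}x_qy_q+\sum_{q,r}\theta_{pqr}x_q^2y_r^2\quad\text{modulo the elements }x_q^2y_p^2 .
\]
These conditions determine $\theta_{pqr}$ modulo $1-\e_rr$. The image of $\mathbf A$ in $\cE$ is the matrix $\mathbf a$ of \eqref{eq:a}.
\end{prop}
\begin{proof}
Modulo $\fb$, the monomials of degree $(0,pq)$ are $y_px_q$, $x_py_q$ and the $x_px_qy_r^2$. So $\mathbf A_{pq}$ is congruent to an expression \eqref{eq:a}, with some coefficients $\lambda'_{pq}$ and $\theta_{pqr}$. By Lemma \ref{lem:alt} and \eqref{eq:bc},
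\[
\sum_{q\neq p}\mathbf A_{pq}x_q\equiv\tilde\alpha_px_p+y_p\sum_q\lambda_{pq}x_q^2\pmod{\fb^2},
\]
where $\tilde\alpha_p$ is a lift of $\alpha(\varphi_p)$. The coefficients of $y_px_q^2$ for $q\neq p$ give $\lambda'=\lambda$. The remaining terms are divisible by $x_p$, and they give the stated congruence.

Let $\theta'$ be the difference of two solutions, and put $\theta'_{ppr}:=0$. Then $\sum\theta'_{pqr}x_q^2y_r^2$ vanishes in $\cB$ modulo the $x_q^2y_p^2$. The first relations in \eqref{eq:B} cannot be involved, since the terms $x_qy_q$ would survive. So $\theta'_{pqr}\equiv0$ modulo $1-\e_rr$ if $r\notin S$.

If $r\in S$, we get $\theta'_{pqr}\equiv h_p\lambda_{rq}$ modulo $1-r$, for some $h_p$ and all $p,q\in S\setminus\{r\}$. Choose $q$ so that $\lambda_{rq}$ has least valuation. From $h_q\lambda_{rq}\equiv0$ we get $h_p\lambda_{rq}\equiv-h_q\lambda_{rp}\equiv0$ for all $p$. Hence $\theta'\equiv0$. Finally, $(1-\e_rr)y_r^2=0$ in $\cE$, so $\mathbf a$ does not depend on the solution.
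\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By the Eichler--Shimura relation, the $T_v-v-1$ kill $J(\Q)[\ell^\infty]$. So the Weil pairing identifies the dual of $J(\Q)[\ell^\infty]^\Omega$ with the largest quotient of $\cT$ on which $G$ acts by $\chi$. This quotient is
\[
\Theta:=\cT^-\Big/\sum_{g\in G}\big((a(g)-\chi(g))\cT^-+b(g)\cT^+\big).
\]
The elements $a(g)-\chi(g)$ and $b(g)$ generate the ideal $\fb R^\circ$. The $b(g)$ span the same $R^\circ_0$-module as the $x_p^2$. By Proposition \ref{prop:tate} and \eqref{eq:E}, $\Theta$ is therefore the quotient of $E$ by two kinds of elements. These are the torsion elements of $R^\circ_{0,D}$, and the $x_p^2v$, where $v$ runs through generators of $\cT^+$ modulo the image of $R^\circ_{-2,D}$. We now apply Propositions \ref{prop:pf} and \ref{prop:theta}.

\subsubsection*{Case 1: $\Omega=\emptyset$}
There is no extra generator $v$, and the torsion is generated by $\Pf(\mathbf A)$. So $\Theta=E/\langle\Pf(\mathbf a)\rangle$.

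\subsubsection*{Case 2: $\Omega=\{q\}$}
There is no torsion. If $q=\ell$, there is no extra generator either, in agreement with the convention $y_\ell=0$. Otherwise there is one, namely the $v$ with $sv=\vartheta$. For every $m\in R^\circ_{-2}$ we have $mx_p^2v=\pm mx_py_q\Pf(\mathbf A^{(p)})$ in $\cT^+$. By \eqref{eq:irr} we may cancel $m$. This gives the stated relations.

\subsubsection*{Case 3: $\#\Omega\geq2$}
There is neither torsion nor an extra generator. So $\Theta=E$.\qed

\subsection{Consequences}
\begin{proof}[Proof of Theorem \ref{thm:pq}]
Let $\ell\geq5$. If $\Omega=\{p,q\}$, then $S$ is empty and $E=0$. If $\Omega=\{q\}$, then $E$ is generated by $x_py_q$, which is killed by the relation in Theorem \ref{thm:main}(2). The case $\Omega=\{p\}$ is symmetric. If $\Omega=\emptyset$, then
\[
E=\Z_\ell/(p-1)\cdot y_px_q\ \oplus\ \Z_\ell/(q-1)\cdot x_py_q,\qquad\Pf(\mathbf a)=\lambda_{pq}y_px_q-\lambda_{qp}x_py_q .
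\]
For $p\neq\ell$, the power residue symbol identifies $\F_p^\times\otimes\Z_\ell$ with $\Z_\ell/(p-1)$ and sends $q$ to $\lambda_{pq}$. For $p=\ell$ both groups are zero. The same holds with $p$ and $q$ exchanged. Since a finite abelian group is isomorphic to its dual, we obtain the first isomorphism. The second is given by the tame symbols, because $K_2(\Z)$ has order $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
If every $1-\e_rr$ is a unit, then $y_r^2=0$ in $\cE$ for all $r$, and hence $y_r=0$. So $E=0$ for every $\Omega$.

For the second assertion, take $\Omega=\emptyset$. Divide $\cE$ by $\ell$, by all $y_r^2$, and by the $y_r$ for which $r$ is not one of the $t$ given primes. Only monomial relations remain. The image of $E$ then has a basis consisting of the products $\prod_{p\in Z}y_p\prod_{p\mid D,\,p\notin Z}x_p$, where $Z$ runs through the sets of $k$ of these primes. The Pfaffian lowers the dimension by at most one.
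\end{proof}

\end{document}
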